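\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}

\title[Explicit bounds with Richert constant $1/2$]{Explicit bounds for the Riemann and Hurwitz\\ zeta functions with Richert constant $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hurwitz zeta function, explicit bounds, Vinogradov integral, entropy}
\subjclass[2020]{Primary 11M06, 11M35, 11L15; Secondary 11D72.}

\begin{document}

\begin{abstract}
We prove that $|\zeta(\sigma+it,u)-u^{-\sigma-it}|\le A|t|^{B(1-\sigma)^{3/2}}\log^{2/3}|t|$ for $1/2\le\sigma\le1$, $|t|\ge3$ and $0<u\le1$, with $(A,B)=(50,3/4)$ and with $(A,B)=(10^{30},1/2)$. Bellotti's values were $(70.7,4.438)$. With an unspecified absolute $A$ we obtain $B=0.48$, and for $\sigma$ near $1$ and $|t|$ large we obtain $(A,B)=(1.09,0.385)$. The main tool is an explicit bound for the Vinogradov integral one step above the critical exponent, proved by an entropy argument.
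\end{abstract}
\maketitle

\section{Introduction}
For $0<u\le1$ let $\zeta(s,u)$ be the Hurwitz zeta function, so that $\zeta(s,1)=\zeta(s)$. The method of Korobov and Vinogradov leads to bounds of the form
\begin{equation}\label{richert}
|\zeta(\sigma+it)|,\quad |\zeta(\sigma+it,u)-u^{-\sigma-it}|\ \le\ A|t|^{B(1-\sigma)^{3/2}}\log^{2/3}|t|.
\end{equation}
For $\zeta(s)$, Richert \cite{Ri} obtained $B=100$, and Cheng \cite{Ch} obtained $(A,B)=(175,46)$. Ford \cite{Fo} proved both bounds with $(A,B)=(76.2,4.45)$, and Bellotti \cite{Be} refined his argument to reach $(70.6995,4.43795)$.

Much smaller values of $B$ are known at the price of a factor $O_\varepsilon(|t|^\varepsilon)$. Heath-Brown \cite{HB} obtained $B=0.4918\ldots$, and $B=2/\sqrt{27}+\varepsilon$ for $\sigma$ close to $1$. Trudgian and Yang \cite{TY} lowered the first value to $0.4865\ldots$. These results rest on the main conjecture in Vinogradov's mean value theorem \cite{BDG,Wo2}. They are not explicit, and they say nothing as $\sigma\to1$. We show that \eqref{richert} itself holds with constants of this quality.

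\begin{theorem}\label{thm:main}
The bounds \eqref{richert} hold for all $|t|\ge3$, $\frac12\le\sigma\le1$ and $0<u\le1$, with each of the pairs
\[
(A,B)=(50,\tfrac34),\qquad (A,B)=(10^{30},\tfrac12).
\]
\end{theorem}

If $A$ is not specified, we can go below the constants of \cite{HB,TY}.

\begin{theorem}\label{thm:48}
In the same range, \eqref{richert} holds with $B=0.48$ and an absolute constant $A$.
\end{theorem}

\begin{theorem}\label{thm:near}
There are absolute constants $\sigma_0<1$ and $t_0$ such that \eqref{richert} holds with $(A,B)=(1.09,0.385)$ for $\sigma_0\le\sigma\le1$ and $|t|\ge t_0$. Moreover, uniformly in $u$,
\[
|\zeta(1+it,u)-u^{-1-it}|\le(\Gamma(\tfrac43)+o(1))\log^{2/3}|t|\qquad(|t|\to\infty),
\]
where $\Gamma(4/3)=0.8929\ldots$.
\end{theorem}

The recent preprint \cite{OAI} gives the zero-free half-plane $\sigma>7/8$ for Dirichlet $L$-functions. This supersedes the Korobov--Vinogradov zero-free region, which we therefore do not discuss. For $\zeta(s)$ itself it also implies asymptotic bounds stronger than Theorems \ref{thm:48} and \ref{thm:near}. It does not apply to a general shift $u$, where there is no Euler product, so the content of those two theorems is their uniformity in $u$.

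As in \cite{Fo,Be}, everything is deduced from exponential sums. A \emph{block} is a finite set $I$ of consecutive elements of $\Z+u$, for some $u$. For real $1\le N\le t$ put
\[
\Sigma(I)=\sum_{z\in I}z^{-it},\quad S(N,t)=\sup_{I\subset(N,\,1.1N]}|\Sigma(I)|,\quad \lambda=\frac{\log t}{\log N},\quad Y=\frac{\log^3N}{\log^2t}.
\]
Let $J_{s,k}(X)$ be the Vinogradov integral, that is, the number of solutions of $\sum_{\nu\le s}(x_\nu^j-y_\nu^j)=0$ $(1\le j\le k)$ in integers from $[1,X]$. Throughout, $K=k(k+1)/2$ and $x_+=\max(x,0)$. The papers \cite{Fo,Be} need $s\approx3.2k^2$. The explicit form of efficient congruencing in \cite{St} has constants too large for this application. The following bound has $s=K+1$ and a usable constant.

\begin{theorem}\label{thm:J}
Let $k\ge2$ and $s=K+1$. Let $p>k$ be a prime with $L=\log p\ge7$, and let $X=p^n$ with $n\ge1$. Then
\[
J_{s,k}(X)\le p^{(k^3-k)/6}X^{2s-K+\Delta},
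\]
where
\begin{equation}\label{Delta}
\Delta=\frac1L\left(\log k!+\frac{(k+1-L)_+^3}{6L-15}\right)+\frac{k(k+1)L}{p}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:S}
For $t\ge3$ and $1\le N\le t$ we have
\[
S(N,t)\le CN^{1-c/\lambda^2}=CNe^{-cY}
\]
with $(C,c)=(2.5,\frac{64}{243})$. If $N\le t^{1/2}$, this also holds with $(C,c)=(4\cdot10^{28},\frac{16}{27})$.
\end{theorem}

Here $1/c=3.79\ldots$ and $1/c=1.6875$, compared with $132.94\ldots$ in \cite{Be}.

Several ingredients come from earlier work. The proof of Theorem \ref{thm:J} uses Mordell's moment bound \cite{Mo} and the congruences behind the Linnik--Karatsuba method and Wooley's multigrade efficient congruencing \cite{Wo1}. Entropy takes the place of H\"older's inequality; see \cite{Ent} for a recent use of entropy in decoupling for the paraboloid. Lemma \ref{lem:mean} is a form of \cite[Lemma 1]{HB}. Lemma \ref{lem:many} uses the classical idea of diminishing ranges. Lemma \ref{lem:one} combines the counting argument of \cite[Lemma 3]{HB} with Vinogradov's shifts $z\mapsto z+ah$. The use of ranges shorter than dyadic to reduce $A$ was proposed in \cite[\S8]{Be}.

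\section{Background}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. The Shannon entropy, with natural logarithms, is denoted by $H$. We use the chain rule and the fact that conditioning does not increase entropy. We also use the following consequence of Jensen's inequality.

\begin{lemma}[Gibbs' inequality]\label{lem:gibbs}
Let $P$ be a random element of a finite set, and let $\phi$ be a map on that set. If $w\ge0$ has sum at most $C$ on each fibre of $\phi$, then $H(P\mid\phi(P))\le\log C-\E\log w(P)$.
\end{lemma}

The next lemma is an explicit form of van der Corput's derivative test.

\begin{lemma}[\cite{AR}]\label{lem:AR}
Let $d\ge2$ and $D=2^d$. Suppose that $f^{(d)}$ is continuous and $0<\mu\le f^{(d)}\le\mu'$ on $(x,x+h]$, where $\lfloor h\rfloor>d$. Then
\[
\frac1h\Big|\sum_{x<n\le x+h}e(f(n))\Big|\le\max\Big\{7.5\Big(\frac{\mu'}{\mu h}\Big)^{\frac2D},\ 5.8\Big(\frac{\mu'^2}{\mu}\Big)^{\frac1{D-2}},\ 10.9(\mu h^d)^{-\frac2D}\Big\}.
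\]
\end{lemma}

\begin{corollary}\label{cor:vdc}
For $2\le d\le8$ and $1<N\le t$ we have
\[
S(N,t)\le31N^{1-\rho_d},\qquad \rho_d=\min\Big(2^{1-d},\frac{d-\lambda}{2^d-2}\Big).
\]
If $d\ge5$ and $N\ge10$, then $31$ may be replaced by $2.5$.
\end{corollary}

\begin{proof}
The bound is trivial for blocks with at most $9$ elements. Otherwise apply Lemma \ref{lem:AR} with $\mu'=(d-1)!\,t/(2\pi N^d)$ and $\mu=1.1^{-d}\mu'$. The bound for the sum is nondecreasing in $h$, so we may put $h=N/10$. The largest of the three resulting constants is $1.09(2\pi\cdot11^d/(d-1)!)^{2/D}$. This is below $31$, and below $2.2$ if $d\ge5$.
\end{proof}

\begin{lemma}[{\cite[proof of Lemma 7.3]{Fo}}]\label{lem:ford}
For $y\ge0$ we have $\int_0^\infty e^{3y^2v-v^3}\,dv\le1.0876\,e^{2y^3}$.
\end{lemma}

The following non-explicit results are needed only for Theorem \ref{thm:48}.

\begin{lemma}\label{lem:known}
{\rm(i)} {\rm(\cite{BDG,Wo2})} We have $J_{K,k}(X)\ll_{k,\varepsilon}X^{K+\varepsilon}$.

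{\rm(ii)} {\rm(\cite[\S4 and Theorem 1]{HB})} We have $S(N,t)\ll_\varepsilon N^{1-\rho+\varepsilon}$ with $\rho=(7-2\lambda)/18$ and with $\rho=(9-2\lambda)/40$. If $4\le\lambda\le5$, this also holds with $\rho=(5-\lambda)/20$.
\end{lemma}

The first two values of $\rho$ come from the exponent pairs $(\frac19,\frac{13}{18})$ and $(\frac1{20},\frac{33}{40})$. The third is Heath-Brown's fifth derivative estimate.

\section{Proof of Theorem \ref{thm:J}}
We first bound the number of repetitions in a random sample.

\begin{lemma}\label{lem:coll}
Let $q$ be a probability distribution on a set of $p$ elements, where $L=\log p\ge7$. Let $\mathcal R$ be $r$ minus the number of distinct values among $r\ge2$ independent samples from $q$. Then
\[
L\,\E\mathcal R\le r(L-H(q))+\delta_r,\qquad \delta_r=\frac{(r+\frac12-L)_+^2}{2L-5}+\frac{2rL^2}{p}.
\]
\end{lemma}

\begin{proof}
Put $\ell=L-3/2$ and $\delta=L\ell/p<0.04$. We claim that for $z>0$ and $v=\ell z/p$,
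\begin{equation}\label{pointwise}
\frac{Lv}{1+v}\le\log z-1+\frac1z+2\delta.
\end{equation}
The left side is at most $\delta z$, while $\log z-1+1/z$ is nonnegative and exceeds $0.19$ for $z\ge2$. This settles $z\le4$. If $v\ge1$, then $\log v\ge\log(1+v)-\frac{3}{2(1+v)}$, so
\[
\frac L{1+v}+\log v\ge\frac\ell{1+v}+\log(1+v)\ge1+\log\ell.
\]
This says that $Lv/(1+v)\le\log z-1$. The same inequality holds at $z=4$, and its left side is convex in $\log z$ for $v\le1$. So it holds for all $z\ge4$, and \eqref{pointwise} follows.

Since $(1-x)^r\le(1-x)/(1+(r-1)x)$ on $[0,1]$, we have
\[
\E\mathcal R=\sum_a\big(rq(a)-1+(1-q(a))^r\big)\le r\sum_aq(a)\frac{(r-1)q(a)}{1+(r-1)q(a)}.
\]
Let $\mu=\min(1,\ell/(r-1))$, and apply \eqref{pointwise} with $z=pq(a)/\mu$, for which $v\ge(r-1)q(a)$. We get
\[
L\,\E\mathcal R\le r\big(L-H(q)+\log(1/\mu)-1+\mu+2\delta\big).
\]
Finally, if $\mu<1$, then
\[
r\big(\log(1/\mu)-1+\mu\big)\le\frac{r(1-\mu)^2}{2\mu}\le\frac{(r-1-\ell)^2}{2(\ell-1)}.\qedhere
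\]
\end{proof}

\subsection{A random sequence of polynomials}
Fix an integer $M$ with $p^M>sX^k$. Let $G$ be the group of polynomials $P(x)=\sum_{j=1}^k\alpha_jx^j$ with coefficients in $p^{-M}\Z/\Z$. For a digit $a\in\{0,\dots,p-1\}$ write $P(a+x)-P(a)=\sum_j\beta_jx^j$, and define
\[
D_aP=\sum_{j=1}^kp^{j-1}\beta_jx^j.
\]
Then $D_a$ is an endomorphism of $G$, and $D_a(pP)=P(a+px)-P(a)$. The elements of $G$ killed by $p$ are the $f/p$, where $f\in\mathbb F_p[x]$ has degree at most $k$ and is taken modulo constants. They satisfy
\begin{equation}\label{deriv}
D_a(f/p)=f'(a)\,x/p.
\end{equation}
Let $\overline P$ be the class of $P$ modulo the subgroup generated by $x/p$. By \eqref{deriv}, the pair $(pP,a)$ determines $\overline{D_aP}$.

Put
\[
W_b(P)=\Big|p^{b-n}\sum_{0\le h<p^{n-b}}e(P(h))\Big|^2,\qquad Q_b(P)=\frac1p\sum_aW_{b+1}(D_a(pP)),
\]
for $0\le b\le n$ and $0\le b<n$ respectively. Thus $W_n=1$, and $Q_b(P)$ depends only on $pP$. Splitting $h$ into classes modulo $p$ gives $W_b(P+f/p)=|p^{-1}\sum_az_ae(f(a)/p)|^2$, where the $z_a$ do not depend on $f$ and $|z_a|^2=W_{b+1}(D_a(pP))$. Orthogonality now gives
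\begin{equation}\label{orth}
\sum_{\xi\bmod p}W_b(P+\xi x/p)=Q_b(P),\qquad \sum_fW_b(P+f/p)^k\le k!\,Q_b(P)^k.
\end{equation}
The second relation is Mordell's: as $p>k$, the first $k$ power sums determine a $k$-tuple in $\mathbb F_p$ up to order.

Choose $P_0\in G$ with probability proportional to $W_0(P_0)^s$. Given $P_b$, let the digit $a_b$ take the value $a$ with probability $W_{b+1}(D_a(pP_b))/(pQ_b(P_b))$, and set $P_{b+1}=D_{a_b}(pP_b)$. This is well defined, since by induction $Q_b(P_b)\ge W_b(P_b)>0$.

Put $T=-\E\log W_0(P_0)$. The mean of $W_0^s$ over $G$ is $X^{-2s}J_{s,k}(X)$, and $\log\sum_PW_0(P)^s=H(P_0)-sT$. The $j$th coefficient of $P_n$ lies in $p^{jn-M}\Z/\Z$, so $H(P_n)\le\log|G|-K\log X$. Hence
\begin{equation}\label{goal}
\log\big(X^{K-2s}J_{s,k}(X)\big)\le H(P_0)-H(P_n)-sT.
\end{equation}

For $i\ge0$ define
\begin{gather*}
\epsilon_b=\E\log\frac{Q_b(P_b)}{W_b(P_b)},\qquad \kappa_{b,i}=L-H(a_b\mid p^iP_b)\qquad(0\le b<n),\\
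\psi_{b,i}=H\big(p^iP_b\,\big|\,\overline{p^iP_b}\big)\qquad(0\le b\le n).
\end{gather*}
These are nonnegative, and $\psi_{b,i}\le L$. The conditional law of $a_b$ depends only on $pP_b$, so $\kappa_{b,0}=\kappa_{b,1}=\E\log(W_{b+1}(P_{b+1})/Q_b(P_b))$. With $\mathcal K_i=\sum_{b<n}\kappa_{b,i}$, this gives
\begin{equation}\label{telescope}
\sum_{b<n}\epsilon_b=T-\mathcal K_1.
\end{equation}
By \eqref{orth} and Lemma \ref{lem:gibbs},
\begin{equation}\label{base}
\psi_{b,0}\le\epsilon_b,\qquad H(P_b\mid pP_b)\le k\epsilon_b+\log k!.
\end{equation}

\subsection{The entropy lost in one step}
\begin{lemma}\label{lem:step}
Let $b<n$ and $1\le i\le k-1$, and put $\phi_{b,i}=\psi_{b+1,i-1}+\kappa_{b,i}-\kappa_{b,i+1}$. Then $\psi_{b,i}\le\phi_{b,i}$, and
\[
H(p^iP_b\mid p^{i+1}P_b,a_b,P_{b+1})\le(k-i)\phi_{b,i}+(k+1-i)\kappa_{b,i}+\delta_{k+1-i}.
\]
\end{lemma}

\begin{proof}
Write $R=p^iP_b$ and $a=a_b$. Then $D_aR=p^{i-1}P_{b+1}$. As $(pR,a)$ determines $\overline{D_aR}$, we have
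\begin{equation}\label{two}
H(D_aR\mid pR,a)\le\psi_{b+1,i-1},\qquad H(a\mid pR)-H(a\mid R)=\kappa_{b,i}-\kappa_{b,i+1}.
\end{equation}
By \eqref{deriv}, the triple $(\overline R,a,D_aR)$ determines $R$. Also $\overline R$ determines $pR$. Therefore
\[
\psi_{b,i}=H(a\mid\overline R)-H(a\mid R)+H(D_aR\mid\overline R,a)\le\phi_{b,i}.
\]

Now let $l=k-i$ and $Z=(pR,a,P_{b+1})$. If $P_b(a+x)-P_b(a)=\sum\beta_jx^j$, then $P_{b+1}$ determines each $p^j\beta_j$. So two values of $R$ compatible with the same $Z$ differ by some $f/p$, with $f$ in the span of $(x-a)^{i+1},\dots,(x-a)^k$. The map $f\mapsto f'/(x-a)^i$ identifies this span with the polynomials of degree less than $l$ over $\mathbb F_p$.

Given $(P_b,a)$, draw digits $\mathbf y=(y_1,\dots,y_l)$ independently from the conditional law of $a$ given $R$. Each pair $(R,y_j)$ has the law of $(R,a)$. Given $R$, the digits $a,y_1,\dots,y_l$ are independent and identically distributed. Put $\mathbf D=(D_{y_j}R)_{j\le l}$. The chain rule gives
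\[
H(R\mid Z)=\big[H(\mathbf y\mid Z)-H(\mathbf y\mid R,Z)\big]+H(\mathbf D\mid Z,\mathbf y)+H(R\mid Z,\mathbf y,\mathbf D).
\]
The bracket is at most $lH(a\mid pR)-lH(a\mid R)$, and the next term is at most $lH(D_aR\mid pR,a)$. By \eqref{two}, these contribute at most $l\phi_{b,i}$.

Once $\mathbf y$ and $\mathbf D$ are also fixed, \eqref{deriv} forces $f'(y_j)=0$ for all $j$. This leaves a space of dimension $l+1-\#\{a,y_1,\dots,y_l\}$. We apply Lemma \ref{lem:coll} with $r=l+1$, conditionally on $R$. It shows that the last term is at most $(l+1)\kappa_{b,i}+\delta_{l+1}$.
\end{proof}

\subsection{Conclusion}
Let $\Phi_i=\sum_{b<n}\phi_{b,i}$ and $\Psi_i=\sum_{b<n}\psi_{b,i}$. By \eqref{telescope} and \eqref{base}, $\Psi_0\le T-\mathcal K_1$. By Lemma \ref{lem:step} and the bound $\psi_{n,i-1}\le L$,
\[
\Psi_i\le\Phi_i\le\Psi_{i-1}+L+\mathcal K_i-\mathcal K_{i+1}.
\]
Induction gives $\Phi_i\le T-\mathcal K_{i+1}+iL$ for $1\le i\le k-1$.

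Next, $H(P_b)=H(a_b,P_{b+1})+H(P_b\mid a_b,P_{b+1})-H(a_b\mid P_b)$, and $(a_b,P_{b+1})$ determines $p^kP_b$. So
\[
H(P_b)-H(P_{b+1})\le\kappa_{b,1}+\sum_{i=0}^{k-1}H(p^iP_b\mid p^{i+1}P_b,a_b,P_{b+1}).
\]
We use \eqref{base} for $i=0$ and Lemma \ref{lem:step} for $i\ge1$, and sum over $b$. By convexity $\sum_{r\le k}(r+\frac12-L)_+^2\le\frac13(k+1-L)_+^3$, so $\log k!+\sum_{r=2}^k\delta_r\le\Delta L$. Thus
\begin{align*}
H(P_0)-H(P_n)&\le\mathcal K_1+k(T-\mathcal K_1)+n\Delta L\\
&\qquad+\sum_{i=1}^{k-1}\big[(k-i)(T-\mathcal K_{i+1}+iL)+(k+1-i)\mathcal K_i\big]\\
&=KT+\mathcal K_1-\mathcal K_k+\frac{k^3-k}6L+\Delta\log X.
\end{align*}
Since $\mathcal K_1\le T$ by \eqref{telescope}, the theorem follows from \eqref{goal}. \qed

\section{Proof of Theorem \ref{thm:S}}
\subsection{Three lemmas}
\begin{lemma}\label{lem:mean}
Let $k\ge3$ and $s,X,\Omega\ge1$ be integers. Let $(y_1,\dots,y_m)$ be a random vector of positive reals, taking finitely many values, with
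\[
t\sum_\nu(y_\nu X)^{k+1}\le\Omega,\qquad t\sum_\nu(y_\nu X)^{k+2}\le1.
\]
Put $\alpha_j=\frac{(-1)^jt}{2\pi j}\sum_\nu y_\nu^j$. Let $\Pi$ be the probability that two independent copies satisfy
\begin{equation}\label{close}
\|\alpha_j-\alpha_j'\|\le(2\pi kX^j)^{-1}\qquad(1\le j\le k).
\end{equation}
Then
\[
\E\Big|\frac1X\sum_{0\le h<X}\prod_\nu(1+y_\nu h)^{-it}\Big|\le2\big((2\pi k)^k\,\Omega\,\Pi\,X^{K-2s}J_{s,k}(X)\big)^{1/(2s)}.
\]
\end{lemma}

\begin{proof}
Let $\beta_j=\alpha_j+\theta_j/(4\pi kX^j)$, with new independent variables $\theta_j$ uniform on $[-1,1]$. The density $\chi$ of $\beta$ on $(\mathbb R/\Z)^k$ satisfies $\int\chi^2\le(2\pi k)^kX^K\Pi$. Let $\omega=\lceil t\sum(y_\nu X)^{k+1}\rceil\in[1,\Omega]$, and put
\[
\varphi_{\omega,\beta}(x)=2\pi\sum_{j\le k}\beta_jx^j+\frac{\omega}{k+1}(-x/X)^{k+1}.
\]
On $[0,X]$, the derivative of $-t\sum\log(1+y_\nu x)-\varphi_{\omega,\beta}(x)$ has modulus at most
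\[
v(x)=\frac1X\Big(\sum_{j\le k}\frac j{2k}(x/X)^{j-1}+(x/X)^k+(x/X)^{k+1}\Big),
\]
and $\int_0^Xv\le1$. Let $g_\omega(\beta,x)$ be the sum of $e^{i\varphi_{\omega,\beta}(h)}$ over $0\le h<x$. By partial summation, the sum over $h$ in the lemma is bounded by
\[
G_\omega(\beta)=|g_\omega(\beta,X)|+\int_0^X|g_\omega(\beta,x)|v(x)\,dx.
\]
For each fixed $\omega$, orthogonality and Minkowski's inequality give $\int G_\omega^{2s}\le2^{2s}J_{s,k}(X)$. Finally, by H\"older's inequality,
\[
\E\,G_\omega(\beta)\le\int\chi\max_\omega G_\omega\le\Big(\int\chi^2\Big)^{1/(2s)}\Big(\sum_{\omega\le\Omega}\int G_\omega^{2s}\Big)^{1/(2s)}.\qedhere
\]
\end{proof}

We apply this to a high power of $\Sigma(I)$, so that the constant in Theorem \ref{thm:J} is shared among many factors. In the notation of that theorem, put
\[
V_0=\Big(\frac{k^3-k}6+k+1+\Delta\Big)L.
\]

\begin{lemma}\label{lem:many}
Let $k\ge10$, and let $s,p,L,\Delta$ be as in Theorem \ref{thm:J}. Let $7\le j_0\le j_1\le k\le2j_0$ be integers. For $j_0\le j\le j_1$ let $w_j$ be integers with $1\le w_j\le\min(k/3,k+1-j)$. Put $w=\max w_j$, $m=\sum w_j$ and $\xi=\frac1{j_1}-\frac1{k+1}$. For $j\le l<j+w_j$ put
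\[
E_{jl}=\min\Big\{\frac1\lambda,\ 1-\frac lj+l\xi,\ \frac l{j(j-1)}\Big\},
\]
omitting the last entry when $j=j_0$. Set
\[
E=\sum_{j,l}E_{jl},\qquad F=E-\Delta\xi,\qquad V=V_0+m(w+4)\log k+\tfrac32k^2.
\]
Suppose that
\begin{equation}\label{side}
k^2t^{1/j_0}\le N\le t,\qquad \log t\ge(k+1)(k+4)L.
\end{equation}
Then every block $I\subset(N,2N]$ satisfies
\begin{equation}\label{eta}
|\Sigma(I)|\le\eta\max(|I|,N/k^2),\qquad \eta=\exp\Big(\frac{V-F\log t}{2sm}\Big).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove $|\Sigma(I)|\le\eta|I|$ when $N/(4k^2)\le|I|\le N/k^2$. Indeed, a longer block is a disjoint union of such blocks, and a shorter one is a difference of two of them with total size at most $N/k^2$. Note that $m\le k^2/3$.

Let $Z=\min I$, and let $X$ be the power of $p$ in $[t^\xi,pt^\xi)$. For $j_0\le j\le j_1$ and $0\le\nu<w_j$ put
\[
a_{j\nu}=\big\lfloor Zt^{-1/j}(1-3\nu/k^2)\big\rfloor,\qquad y_{j\nu}=a_{j\nu}/z_{j\nu},\qquad v_{j\nu}=t^{1/j}y_{j\nu},
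\]
where the $z_{j\nu}$ are independent and uniform on $I$. By \eqref{side}, for all real $z_{j\nu}\in[Z,Z+|I|]$ we have
\begin{equation}\label{box}
1-\frac1k\le1-\frac{3\nu+2}{k^2}\le v_{j\nu}\le1-\frac{3\nu}{k^2}.
\end{equation}
In particular $y_{j\nu}X\le pt^{-1/(k+1)}$. By \eqref{side}, Lemma \ref{lem:mean} applies with $\Omega=mp^{k+1}$. We claim that
\begin{equation}\label{Pi}
\Pi\le k^{m(w+4)}t^{-E}.
\end{equation}

Fix the second copy in \eqref{close}, and choose the groups $(z_{j\nu})_\nu$ in the order $j=j_1,\dots,j_0$. Suppose the groups above $j$ are fixed, and let $j\le l<j+w_j$. The remaining groups contribute to $(-1)^l\alpha_l$ the amount
\[
\frac{t^{1-l/j}}{2\pi l}\Big(\sum_\nu v_{j\nu}^l+\theta\Big),\qquad 0\le\theta\le mt^{-l/(j(j-1))}\le1,
\]
with $\theta=0$ if $j=j_0$. This amount lies in $[0,1/4]$. So \eqref{close} confines $\sum_\nu v_{j\nu}^l+\theta$ to a single interval of length at most $2X^{-l}t^{l/j-1}$. Increasing each $z_{j\nu}$ by at most $1$ decreases $\sum_\nu v_{j\nu}^l$ by at most $wk/N$. Hence, on the unit cubes based at the admissible tuples $(z_{j\nu})_\nu$, the sum $\sum_\nu v_{j\nu}^l$ lies in a fixed interval of length at most
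\[
(2+m+wk)t^{-E_{jl}}\le0.7k^2t^{-E_{jl}}.
\]

The map $(v_\nu)_\nu\mapsto(\sum_\nu v_\nu^l)_{j\le l<j+w_j}$ has Jacobian
\[
\pm\prod_ll\cdot\prod_\nu v_\nu^{j-1}\cdot\prod_{\nu<\nu'}(v_\nu-v_{\nu'}).
\]
It is injective on the box \eqref{box}. Indeed, the difference of its values at $v$ and $v'$ is a matrix times $v-v'$, and by multilinearity the determinant of this matrix is an average of Jacobians of one sign. On the box we have $v_\nu-v_{\nu'}\ge k^{-2}$, $v_\nu^j\ge1/3$ and $|dz_\nu/dv_\nu|\le(2N+1)/v_\nu$. Comparing volumes, the proportion of admissible tuples is at most
\[
k^{w_j(w_j-1)}\prod_l\frac{3(2N+1)}{|I|}\cdot\frac{0.7k^2t^{-E_{jl}}}{l}\le\prod_lk^{w+4}t^{-E_{jl}}.
\]
Multiplying over $j$ proves \eqref{Pi}.

Now suppose that $|\Sigma(I)|>\eta|I|$. As $F\le m$, we have $\eta\ge t^{-1/(2k+2)}$. For $0\le h<X$, it follows from \eqref{side} that
\[
\Big|\frac{\Sigma(I+a_{j\nu}h)}{\Sigma(I)}-1\Big|\le\frac{2a_{j\nu}X}{\eta|I|}\le16k^2pt^{-1/(2k+2)}\le\frac1{100m}.
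\]
We multiply these $m$ ratios and average over $h$. This gives
\[
\Big(\frac{|\Sigma(I)|}{|I|}\Big)^m\le1.02\ \E\Big|\frac1X\sum_{0\le h<X}\prod_{j,\nu}(1+y_{j\nu}h)^{-it}\Big|.
\]
For $k\ge10$ we have $2.04^{2s}m(2\pi k)^k\le e^{3k^2/2}$. So Lemma \ref{lem:mean}, \eqref{Pi} and Theorem \ref{thm:J} bound the right side by $\eta^m$, a contradiction.
\end{proof}

For small $\lambda$ we get a better exponent from a single factor and an average over $a$.

\begin{lemma}\label{lem:one}
Let $k\ge4$, $s\ge K$ and $b\ge2$ be integers. Suppose that $\frac23(k+1)\le\lambda\le k$ and $t\ge b^{(k+1)(k+2)}$. Put $U=N^{2-\lambda/k}$ and $X_0=U^{1/(2k-1)}$. If $J_{s,k}(X)\le\Theta X^{2s-K}$ for some integer $X\in[X_0,bX_0]$ and some $\Theta\ge1$, then
\[
S(N,t)\le4N\Big((400k)^kb^{k+1}\Theta\,\frac{1+\log U}U\Big)^{1/(2s)}.
\]
\end{lemma}

\begin{proof}
Put $M=t^{1/k}$, $R=N/M\ge1$ and $\Lambda=1+\log R$. Thus $U=N^2/M\ge R$. The lower bound on $\lambda$ says that $X_0\le t^{1/(k(k+1))}$.

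Let $I\subset(N,1.1N]$ be a nonempty block. Choose $z$ uniformly from $I$. Independently, choose $a$ uniformly from the integers in $(R/2,R]$, of which there are at least $R/3$. Then $x=z/a\in[M,4M]$, and Lemma \ref{lem:mean} applies with $m=1$, $y=1/x$ and $\Omega=b^{k+1}$. We count the quadruples $(z,a,z',a')$ satisfying \eqref{close}.

The condition with $j=k$ gives $|(M/x)^k-(M/x')^k|\le X^{-k}$. So $r=x-x'$ satisfies $|r|\le\varrho$, where $\varrho=4^kMX_0^{-k}\ge1$.

Fix $a,a'$ and let $d=\gcd(a,a')$. The values of $r$ lie in a progression with difference $\tau=d/(aa')$. The pairs $(z,z')$ with a given $r$ form at most $d$ chains under $(z,z')\mapsto(z+a,z'+a')$, and along a chain $x$ moves in steps of $1$. The values $|r|<\tau$ therefore give at most $8dM$ pairs.

For the other values of $r$, regard $\alpha_{k-1}-\alpha'_{k-1}$ as a function $g(x)$. It is monotonic and of one sign, and
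\[
|g(x)|\le\frac{|r|}{2\pi},\qquad |g'(x)|\ge\frac{|r|}{2\pi4^kM}.
\]
So the number of points of a chain that satisfy the condition with $j=k-1$ is at most
\[
(1+|r|)\Big(1+\frac{\varrho X_0}{2|r|}\Big)\le2\varrho X_0\Big(1+\frac1{|r|}\Big).
\]
Summing over the chains with $\tau\le|r|\le\varrho$ gives at most
\[
4\varrho X_0aa'\big(\varrho+1+\log(\varrho R^2)\big)\le8\varrho^2X_0R^2\Lambda=8\cdot16^kM\Lambda
\]
pairs. Since $\sum_{a,a'}d\le R^2\Lambda$, we obtain $\Pi\le9\cdot16^{k+1}M\Lambda/|I|^2$.

Shifting $I$ by $ah$ changes $\Sigma(I)$ by at most $2RX$. Lemma \ref{lem:mean} therefore gives
\[
|\Sigma(I)|\le2RX+2|I|\big((400k)^kb^{k+1}\Theta\Lambda M/|I|^2\big)^{1/(2s)}.
\]
The right side increases if $|I|$ is replaced by $N$. Also $RX\le Nt^{-1/(k+2)}\le NU^{-1/(2s)}$. The lemma follows.
\end{proof}

\subsection{A reduction}\label{sec:red}
Let $Y_*=12.2$ for the first pair $(C,c)$ in Theorem \ref{thm:S}, and $Y_*=115$ for the second. The convex function $e^{cy}(\frac1{10}+e^{-y})$ is at most $C$ at $y=0$ and at $y=Y_*$. Since $N\ge e^Y$, the trivial bound $S(N,t)\le N/10+1$ settles the case $Y\le Y_*$.

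From now on $Y\ge Y_*$. As $\log t=\lambda^3Y$, the number $\eta$ in \eqref{eta} equals $e^{-\gamma(Y-Y_0)}$, where
\[
\gamma=\frac{\lambda^3F}{2sm},\qquad Y_0=\frac V{\lambda^3F}.
\]
A bound $S(N,t)\le(N/10+1)\eta$ therefore suffices, provided that
\begin{equation}\label{need}
\gamma\ge c\quad\text{and}\quad Y_0\le Y_*.
\end{equation}
Note that $64/243<0.2634$ and $16/27<0.5926$.

In Lemma \ref{lem:many} we always take $j_0=\lceil\lambda+0.1\rceil$. In this section it is applied with $\lambda\ge6.3$, $j_0\le1.2\lambda$, $k\le1.6\lambda$ and $L\le1.5\lambda$. Then \eqref{side} holds, because
\[
\log(Nt^{-1/j_0})\ge\frac{0.1Y\lambda^2}{j_0}\ge\lambda\ge2\log k,\qquad (k+1)(k+4)L\le7\lambda^3.
\]

\subsection{Small $\lambda$}
We use Corollary \ref{cor:vdc}. On each interval below, the minimum of $\lambda^2\rho_d$ is attained at an endpoint.
\[
\begin{array}{c|cccccccc}
\lambda\text{ from}&1&1.5&2&2.25&3.1&3.7&4.5&6\\
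\text{to}&1.5&2&2.25&3.1&3.7&4.5&6&6.3\\\hline
d&2&3&3&4&5&5&7&8\\
\lambda^2\rho_d\ge&0.5&0.562&0.632&0.617&0.593&0.337&0.285&0.265
\end{array}
\]
This proves the second bound for $2\le\lambda\le3.7$. It also proves the first bound for $\lambda\le6.3$: when $d\le4$, we use $31e^{-Y/2}\le2.5e^{-0.2634Y}$ for $Y\ge12.2$.

\subsection{The first bound for $6.3\le\lambda\le58.9$}
Here $7\le j_0\le59$. Put $\lambda_0=\max(6.3,j_0-1.1)$, so that $\lambda_0\le\lambda\le\lambda_0+1$. We apply Lemma \ref{lem:many} with the parameters below; the length of the list $(w_j)$ determines $j_1$. The table also gives numbers $\mathcal E,\mathcal D,\mathcal V$ such that, at $\lambda=\lambda_0$,
\[
\lambda_0E\ge\mathcal E,\qquad \lambda_0\Delta\xi\le\mathcal D,\qquad V/\lambda_0^2\le\mathcal V.
\]
{\small
\[
\begin{array}{c|c|c|c|r|r|r|l|c}
j_0&(w_j)&k-j_0&p&\mathcal E&\mathcal D&\mathcal V&\gamma\ge&Y_0\le\\\hline
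7&2,3&3&2999&4.29&0.50&41.8&0.268&11.1\\
8&2,3&3&2999&4.25&0.54&45.1&0.2636&12.2\\
9&2,3&3&2999&4.39&0.62&43.7&0.297&11.6\\
10&2,3&3&2999&4.49&0.72&43.0&0.324&11.5\\
11&2,3&3&2999&4.53&0.83&42.8&0.342&11.6\\
12&2,3&3&2999&4.56&0.96&42.9&0.353&12.0\\
13\text{--}20&3,3,4&5&20011&8.58&2.07&76.6&0.267&11.8\\
21\text{--}35&4,4,5,5,6&9&10^6+3&21.06&4.81&175&0.287&10.8\\
36\text{--}59&7\text{ (nine times)}&18&10^9+7&56.47&11.64&475&0.291&10.6
\end{array}
\]}

The first six rows come from direct substitution. For example, if $j_0=8$, then $\xi=\frac1{36}$, $E=\frac1{6.9}+\frac18+\frac18+\frac5{36}+\frac1{12}$, $\Delta<2.78$ and $V<2146$.

In the last three rows only the two extreme values of $j_0$ need to be substituted. To see this, let $j_0$ increase with $j-j_0$, $l-j$ and $w'=k+1-j_1$ fixed. At $\lambda=\lambda_0$ we have
\[
\lambda_0E_{jl}\ge\min\Big\{\frac{\lambda_0}{j-1},\ \frac{\lambda_0}j\Big(\frac{w'jl}{j_1(k+1)}-(l-j)\Big)\Big\},\qquad
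\lambda_0\Delta\xi=w'\,\frac{\lambda_0}{j_1}\,\frac\Delta{k+1}.
\]
Both right sides are positive and increasing. So $\mathcal E$ is computed at the first $j_0$, and $\mathcal D$ at the last. After $\Delta$ and $\log k$ are replaced by their last values, $V$ is a polynomial in $\lambda_0$ with positive coefficients. Then $V/\lambda_0^2$ is convex, and is largest at an endpoint.

Finally, $\lambda E$ is nondecreasing in $\lambda$, and $\mathcal D\le\mathcal E/3$. Hence
\[
\lambda^3F\ge\lambda^2\mathcal E-\lambda^3\mathcal D/\lambda_0\ge\lambda_0^2(\mathcal E-\mathcal D).
\]
Thus $Y_0\le\mathcal V/(\mathcal E-\mathcal D)$ and $\gamma\ge\lambda_0^2(\mathcal E-\mathcal D)/(2sm)$, and the latter is smallest at the first $j_0$ of a row. This gives the last two columns, and \eqref{need} follows.

\subsection{The second bound for $3.7\le\lambda\le28.9$}
Apply Lemma \ref{lem:one} with $k=\lceil\lambda\rceil$, $s=K+1$, $b=p$ and $X$ a power of $p$. By Bertrand's postulate we may take $60\le L\le60.7$ if $k\le5$, and $16\le L\le16.7$ if $6\le k\le29$. The hypotheses hold because $\log t\ge115\lambda^3$.

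Theorem \ref{thm:J} allows $\Theta=p^{(k^3-k)/6+\Delta}U^{\Delta/(2k-1)}$. Also $1+\log U\le1000U^{0.001}$ and $1000\cdot40^{2s}(400k)^k\le e^{8k^2}$. Therefore $S(N,t)\le\eta N/10$, where $\eta$ is as in \eqref{eta} with
\[
m=1,\qquad \lambda^3F=\lambda^2\Big(2-\frac\lambda k\Big)\Big(0.999-\frac\Delta{2k-1}\Big),\qquad V=V_0+8k^2.
\]
For fixed $k$, the quantity $\lambda^3F$ increases with $\lambda$.

If $k\le5$, then $\Delta/(2k-1)\le0.009$. For $k=4$ we get $\lambda^3F\ge14.5$, $2s=22$ and $V\le1100$. For $k=5$ we get $\lambda^3F\ge19$, $2s=32$ and $V\le1800$. In both cases \eqref{need} holds.

If $6\le k\le29$, then $\Delta/(2k-1)\le0.116$, and this ratio is at most $0.038$ for $k=6$. The ratio $\lambda^2(2-\lambda/k)/(2s)$ is at least $0.662$ for $k=6$, and at least $0.709$ for $k\ge7$. So $\gamma\ge0.62$. Moreover,
\[
Y_0\le\frac{16.7\big((k^3-k)/6+k+8\big)+8k^2}{0.883(k-1)^2}\le109,
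\]
as the middle expression is convex and is largest at $k=29$. Again \eqref{need} holds.

\subsection{Large $\lambda$}\label{sec:large}
Let $r\ge1$ be an integer with $j_0\ge15r$. In Lemma \ref{lem:many} take
\[
j_1=j_0+3r-1,\qquad k=j_0+6r-2,\qquad w_j=2r,\qquad m=6r^2.
\]
Then
\[
j\Big(1-\frac lj+l\xi\Big)=\frac{3rjl}{j_1(k+1)}-(l-j)\ge\frac{3rj_0(j_0+2r-1)}{(j_0+3r-1)(j_0+6r-1)}-(2r-1)\ge1.
\]
The last step is equivalent to $j_0(j_0-12r+1)\ge2(3r-1)(6r-1)$, which holds as $j_0\ge15r$. So $E_{jl}\ge1/j$. By convexity $E\ge m/\bar j$, where $\bar j=(j_0+j_1)/2\le\lambda+2.1r$. It follows that
\[
F\ge(1-\theta)\frac m{\bar j},\qquad \theta=\frac\Delta{2r(k+1)}.
\]
Put $x=\lambda/r$, and note that $k^2\le2s\le(\lambda+6r)^2$. If $\theta<1$ and $V\le0.17k^3L$, we conclude that
\begin{equation}\label{large}
\gamma\ge\frac{(1-\theta)x^3}{(x+2.1)(x+6)^2},\qquad Y_0\le\frac{0.17}{6(1-\theta)}\cdot\frac{(x+6)^3(x+2.1)}{x^3}\cdot\frac Lr.
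\end{equation}
The first bound is increasing in $x$, and the second is convex in $x$.

For the first bound of the theorem it remains to treat $j_0\ge60$. Take $r=\lfloor j_0/15\rfloor\ge4$ and $7r\le L\le7.18r$. Then $14.7\le x\le18.5$ and $20.5r\le k\le24.25r-1$. From \eqref{Delta} we get $\Delta\le k+1$, whence $\theta\le1/8$ and $V\le0.17k^3L$. Now \eqref{large} gives $\gamma\ge0.38$ and $Y_0\le11.2$.

For the second bound it remains to treat $j_0\ge30$. Take $r=\lfloor j_0/30\rfloor$ and $40r\le L\le40.7r$. Then $28.9\le x\le58.9$ and $34r\le k\le64r-1$. From \eqref{Delta} we get $\Delta\le0.13(k+1)$, whence $\theta\le0.065$ and $V\le0.17k^3L$. Now \eqref{large} gives $\gamma\ge0.597$ and $Y_0\le101$.

So \eqref{need} holds in both cases, and Theorem \ref{thm:S} is proved. \qed

\section{Proof of Theorem \ref{thm:main}}
By conjugation we may assume $t\ge3$. In this section $s=\sigma+it$. Let $\mathcal Z$ denote either left side of \eqref{richert}, with $u=1$ in the case of $\zeta(s)$. For $n_0=\lfloor t-u\rfloor$, Euler summation gives
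\[
\zeta(s,u)=\sum_{0\le n\le n_0}(n+u)^{-s}+\frac{(n_0+u)^{1-s}}{s-1}-\frac{(n_0+u)^{-s}}2-s\int_{n_0}^\infty\frac{\{x\}-\frac12}{(x+u)^{s+1}}\,dx.
\]
The second and third terms have total modulus at most $1$. In the last term we expand $\{x\}-\frac12$ in its Fourier series and apply the first derivative test. This bounds it by
\[
\frac{|s|}{(t-1)^{3/2}}\sum_{\nu\ge1}\frac2{\pi\nu(2\pi\nu-1.5)}<1.
\]
Allowing a further $1$ for the first term of $\zeta(s)$, we have
\begin{equation}\label{trunc}
\mathcal Z\le3+\Big|\sum_{z\in\Z+u,\ 1<z\le t}z^{-s}\Big|\le3+\sum_{N=1.1^j\le t}N^{-\sigma}S(N,t),
\end{equation}
by partial summation, where $j$ runs over nonnegative integers.

For $c>0$ put $B(c)=2/\sqrt{27c}$. The function $(1-\sigma)x-cx^3/\log^2t$ is unimodal on $x\ge0$, with maximum $B(c)(1-\sigma)^{3/2}\log t$. Comparing a sum with an integral and using Lemma \ref{lem:ford}, we get for $\delta>0$
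\begin{equation}\label{gauss}
\sum_{N=(1+\delta)^j}N^{1-\sigma}e^{-cY}\le\Big(1+\frac{1.0876\log^{2/3}t}{c^{1/3}\log(1+\delta)}\Big)t^{B(c)(1-\sigma)^{3/2}}.
\end{equation}
When $\sigma=1$, the constant $1.0876$ may be replaced by $\int_0^\infty e^{-v^3}dv=\Gamma(4/3)$.

For the first pair in Theorem \ref{thm:S} we have $B(c)=3/4$. Then \eqref{trunc} and \eqref{gauss} give
\[
\mathcal Z\le(5.5+44.6\log^{2/3}t)\,t^{\frac34(1-\sigma)^{3/2}}\le50\,t^{\frac34(1-\sigma)^{3/2}}\log^{2/3}t.
\]

For the second pair we treat the terms with $t^{1/2}<N\le t$ separately. There are at most $7\log t$ of them. Corollary \ref{cor:vdc}, with $d=2$ for $\lambda\le3/2$ and $d=3$ otherwise, gives $S(N,t)\le31N^{1/2}t^{1/6}$. Also $x/2-1/12\le0.48x^{3/2}-0.0029$ for $x\ge0$. So these terms contribute at most
\begin{equation}\label{tail}
217\,t^{(1-\sigma)/2-1/12}\log t\le10^5\,t^{0.48(1-\sigma)^{3/2}}.
\end{equation}
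Here $B(c)=1/2$, and by \eqref{gauss} the other terms contribute at most
\[
4\cdot10^{28}(1+13.6\log^{2/3}t)\,t^{\frac12(1-\sigma)^{3/2}}.
\]
Hence $A=10^{30}$ is admissible. \qed

\section{Proof of Theorem \ref{thm:48}}
We first record what Lemma \ref{lem:many} gives as $\lambda\to\infty$.

\begin{lemma}\label{lem:asym}
For $0<\varepsilon<1$ there is a $\lambda_1(\varepsilon)$ such that, for $\lambda\ge\lambda_1$ and every block $I\subset(N,2N]$,
\[
|\Sigma(I)|\le e^{\varepsilon-(1-\varepsilon)Y}\max(|I|,\varepsilon N).
\]
\end{lemma}

\begin{proof}
This is trivial if $Y\le\varepsilon$. Otherwise use the parameters of \S\ref{sec:large} with $r=\lfloor\lambda^{0.9}\rfloor$ and $L=\lambda^{0.7}+O(1)$. For large $\lambda$ we have $V\le0.17k^3L$ and $k^{-2}\le\varepsilon$. Also \eqref{side} holds, since $\log(Nt^{-1/j_0})\gg\varepsilon\lambda$ and $\log t\ge\varepsilon\lambda^3$. Now $x\sim\lambda^{0.1}$ and $\theta\ll\lambda^{-0.3}$. So \eqref{large} gives $\gamma\ge1-O(\lambda^{-0.1})$ and $Y_0\ll\lambda^{-0.1}$, and the claim follows from \eqref{eta}.
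\end{proof}

Since $B(0.645)<0.48$, it suffices by \eqref{trunc}--\eqref{tail} to show that $S(N,t)\ll N^{1-0.645/\lambda^2}$ uniformly for $\lambda\ge2$. Lemma \ref{lem:asym} gives this for $\lambda\ge\lambda_1(1/3)$. For the remaining bounded range of $\lambda$, it is enough to prove $S(N,t)\ll_\varepsilon N^{1-\rho+\varepsilon}$ with $\lambda^2\rho\ge0.648$.

Lemma \ref{lem:known}(ii) does this on $[2,2.7]$, $[2.7,10/3]$ and $[4,4.1]$, using the three values of $\rho$ in turn. Elsewhere we may assume $t$ is large, and we apply Lemma \ref{lem:one} with $k=\lceil\lambda\rceil$, $s=K$ and $b=2$. By Lemma \ref{lem:known}(i) we may take
\[
\rho=\frac{2-\lambda/k}{k(k+1)}.
\]
Then $\lambda^2\rho\ge35/54>0.648$ on $[10/3,4]$, and $\lambda^2\rho\ge0.66$ on $[4.1,5]$. For $k\ge6$ we have $\lambda^2\rho\ge(1-1/k)^2>0.69$. \qed

\section{Proof of Theorem \ref{thm:near}}
Fix a small $\varepsilon>0$ and let $\lambda_1=\lambda_1(\varepsilon)$. Suppose $1-\sigma\le1/(8\lambda_1^2)$. By the first bound of Theorem \ref{thm:S}, the terms with $z>t^{1/\lambda_1}$ contribute $O_\varepsilon(1)$ to the first sum in \eqref{trunc}.

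Split the other terms into blocks in $(N,(1+\varepsilon)N]$, where $N=(1+\varepsilon)^j$. By Lemma \ref{lem:asym} and partial summation, each block contributes at most $N^{-\sigma}(\varepsilon N+1)e^{\varepsilon-(1-\varepsilon)Y}$. Hence \eqref{gauss} gives
\[
\mathcal Z\le(1.0876+O(\varepsilon))\,t^{B(c)(1-\sigma)^{3/2}}\log^{2/3}t+O_\varepsilon(1),\qquad c=1-\varepsilon,
\]
with $\Gamma(4/3)$ in place of $1.0876$ when $\sigma=1$. Since $B(1)=2/\sqrt{27}<0.385$ and $\varepsilon$ is arbitrary, both statements follow. \qed

\section{Some possible improvements}
We have not improved the exponents $3/2$ and $2/3$ in \eqref{richert}. Nor have we gone below $B=2/\sqrt{27}$ as $\sigma\to1$, which is also the limit reached in \cite{HB} with a loss of $|t|^\varepsilon$. Along the present lines this would need $S(N,t)\ll N^{1-c/\lambda^2}$ with a fixed $c>1$ for large $\lambda$. Lemma \ref{lem:many} cannot give this, since it always has $F\le m/\lambda$ and $2s\ge\lambda^2$.

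A more modest goal is $B=1/2$ with a small value of $A$. We did not optimize the constant $10^{30}$. Its main source is the factor $p^{(k^3-k)/6}$ in Theorem \ref{thm:J}, which comes from the trivial bound $\psi_{n,i}\le L$.

\end{document}
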